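# Tight Approximation Thresholds for Coordinated Motion Planning and Token Swapping

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how well the total movement of many labeled robots on a graph can be approximated in polynomial time. For three settings in which robots can get past one another, we determine the answer exactly, assuming P ≠ NP. The best possible ratio is (1) 4 for Token Swapping, where the strongest previous lower bound was 14/13; (2) 3 for energy-minimizing Coordinated Motion Planning when adjacent robots may exchange places; and (3) 2 for the standard problem, without exchanges, when the robots start and end at pairwise non-adjacent junctions. We also show that the known fixed-parameter additive approximation for $k$ robots has no polynomial-time counterpart: for no constant $C$ can one guarantee energy $C\cdot\mathrm{OPT}+k^C$. All four lower bounds follow from one deterministic reduction to a routing problem.

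## 1 Introduction

Moving labeled objects through a shared network with little total movement is a basic task in warehouse automation, in sliding puzzles and in the compilation of quantum circuits. Its cost has two parts. Every object must cover the distance to its destination, and other objects must make way and return. The first part is easy to compute. The second can be shared among objects that follow the same paths, and this article asks how much of that saving an efficient algorithm can find.

In Coordinated Motion Planning (CMP), also called Multi-Agent Pathfinding, $k$ robots on a graph must reach their destinations without colliding, and we minimize the *energy*, that is, the number of moves. Its generalization GCMP also admits robots without destinations. Deligkas, Eiben, Ganian, Kanj and Ramanujan [7] approximated GCMP on every graph within an additive error of $O(k^5)$, in time $f(k)\cdot n^{O(1)}$. This leaves open what can be guaranteed when there are many robots.

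The question has been studied most closely for Token Swapping [21]. Here every vertex carries a robot, or *token*, and an operation swaps the tokens on an edge. Miltzow et al. [17] gave a 4-approximation and proved APX-hardness. Hiken and Wein [13] raised the lower bound to $14/13$ and showed that a broad class of algorithms cannot beat 4. To our knowledge, these are the best previous bounds.

**Contribution.** Our main result closes this gap.

> **Theorem 1.** For every $\varepsilon>0$, it is NP-hard to approximate Token Swapping within $4-\varepsilon$.

We also obtain exact thresholds for energy minimization. The first concerns GCMP *with exchanges*, in which two robots may use an edge in opposite directions at the same time (cf. [15]).

> **Theorem 2.** GCMP with exchanges has a 3-approximation algorithm. For every $\varepsilon>0$, it is NP-hard to approximate within $3-\varepsilon$, even if all robots have destinations.

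The next two results concern exactly the model of [7]. Call the starting vertices and destinations *terminals*. An instance is *separated* if all terminals have degree at least 3, no two terminals are adjacent, and no robot starts at another robot's destination.

> **Theorem 3.** GCMP has a 2-approximation algorithm on separated instances. For every $\varepsilon>0$, it is NP-hard to approximate within $2-\varepsilon$ on such instances, even if all robots have destinations.

> **Theorem 4.** Let $C\ge1$ be an integer. Unless P = NP, no polynomial-time algorithm finds a schedule of energy at most $C\cdot\mathrm{OPT}+k^C$ for every feasible instance of CMP.

Thus the additive approximation of [7] cannot be made polynomial, even if a constant factor is conceded as well. The lower bounds in Theorems 1–3 hold on graphs whose maximum degree depends only on $\varepsilon$. The matching algorithms are simple, and the one in Theorem 2 is adapted from [17]. Our contribution is the proof that they are optimal.

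The common tool is a gap theorem for routing (Theorem 7). It is NP-hard to tell whether a set of robots can be routed with heavy, balanced two-way traffic on nearly every passage they use, or whether all reasonably short routings are nearly disjoint. An overview opens Section 3.

**Further Related Work.** Energy minimization is fixed-parameter tractable in $k$ on solid grids [8], on graphs of bounded treewidth [7] and on discretized simple polygons [5]. It is NP-hard on subgrids [11] and, by recent work, on trees [10, 14]. Routing one or a few robots through a crowd is studied in [18, 6], and inapproximability for other objectives in [15, 20]. On trees, Token Swapping is NP-hard [1] and has a 2-approximation [21].

Our reduction borrows three ideas. Encoding the answers of a proof system as canonical paths, and excluding other paths by randomness and high girth, comes from Andrews' work on buy-at-bulk network design [2]. The soundness notion in Lemma 8 is that of Feige's multi-prover system [9]. Using constant-size random gadgets inside a large explicit structure is modeled on constructions of lossless expanders [4, 12].

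## 2 Terminology and Problem Definition

Graphs are undirected, and simple unless stated otherwise. We write $[n]=\{1,\dots,n\}$. Approximation algorithms run in polynomial time.

**Tools.** We use the following consequence of the PCP theorem [3] and parallel repetition [19]; see [9] for this regular form.

> **Proposition 5 (Label Cover).** For every $\delta>0$ there are integers $d_1,d_2$ and a finite alphabet $\Sigma$ for which the following is NP-hard. The input is a bipartite graph with left degrees $d_1$ and right degrees $d_2$, and a nonempty relation $\Pi_e\subseteq\Sigma^2$ for each edge $e$. Distinguish whether some labeling of the vertices satisfies all relations, or every labeling satisfies at most a $\delta$ fraction of them.

We also use McDiarmid's inequality [16]. Suppose a function of $n$ independent random variables changes by at most 2 when one variable changes. Then it exceeds its mean by $t$ or more with probability at most $\exp(-t^2/(2n))$.

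**Problem Definition.** Robots start at distinct vertices. Some are *marked* and have distinct destinations, and the others are *free*. In a time step, each robot waits or moves along an edge, subject to two rules:

1. No two robots end the step on the same vertex.
2. No two robots use the same edge in opposite directions.

A *schedule* is a sequence of steps after which every marked robot is at its destination. Its *energy* is the total number of moves.

> **GCMP**
> *Input:* A graph and $k$ marked or free robots on it.
> *Problem:* Find a schedule of minimum energy.

CMP is the case without free robots. In GCMP *with exchanges*, Rule 2 is dropped.

> **Token Swapping**
> *Input:* A graph with one token on each vertex, and distinct destinations for the tokens.
> *Problem:* Bring all tokens to their destinations with the fewest swaps along edges.

We assume that each destination lies in the same component as the corresponding starting vertex. Components can be solved separately, so our lower bounds also hold for connected graphs. In our reductions, a *resident* is a robot or token whose destination is its starting vertex. The others are *travelers*.

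## 3 A Gap Theorem for Routing through Shared Lanes

We first give the intuition. Each traveler represents a constraint and has one route for each way of satisfying it. The route passes through long paths, called lanes, which represent labels of variables. If all constraints can be satisfied together, the travelers agree on labels and meet on the same lanes. Otherwise they mostly disagree.

Disagreement is not enough for a tight bound, since even pairing travelers up would save a constant fraction of the cost. We therefore represent a label by a large pool of lanes, from which routes draw at random. Travelers are then likely to meet only if their label is popular. Each route draws many lanes for each of its variables, so a choice among a few routes cannot create many coincidences. Finally, the structure is locally a tree, which forces short paths to follow the routes.

> **Definition 6 (Lane System).** A *lane system* with parameters $L,K$ consists of lanes, depots and $N$ demands.
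>
> - The *lanes* are disjoint paths with $L$ edges, partitioned into $K$ *layers*. Each has a left and a right end.
> - The *depots* are further vertices. Demand $j$ has distinct depots $s_j,t_j$ as its source and target. Every depot is the source of exactly one demand and the target of exactly one.
> - Demand $j$ has a nonempty set of *routes*. A route is a path $s_j,p_0,\Lambda_1,p_1,\dots,\Lambda_K,p_K,t_j$. Here $\Lambda_r$ is a lane of layer $r$, taken in either direction, and the *ports* $p_0,\dots,p_K$ are vertices belonging to this route alone.
>
> The *graph* $G$ of the system is the union of its lanes and routes.

A *routing* picks one route for each demand. If $f$ of its routes take a lane from left to right and $b$ take it from right to left, the *imbalance* of that lane is $|f-b|$. The imbalance of the routing is the sum over all lanes. A routing uses $KN$ lanes when counted with multiplicity.

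> **Theorem 7.** For every odd $L\ge15$ there is a constant $K$ such that it is NP-hard to distinguish the following two kinds of lane systems, even when the maximum degree is bounded in terms of $L$.
>
> **(Yes)** Some routing uses at most $KN/L^2$ distinct lanes and has imbalance at most $2KN/L$.
>
> **(No)** If $P_j$ is an $s_j$–$t_j$ path in $G$ for each demand $j$, and these paths have total length at most $L^2KN$, then together they contain at least $(1-7/L)KN$ distinct lanes.

### 3.1 The Constraint System

A *constraint system* has variables partitioned into $V_1,\dots,V_L$. Each constraint $c$ has variables $u_i(c)\in V_i$ for $i\in[L]$, and a nonempty set of *options*. An option is a tuple $\alpha=(\alpha_1,\dots,\alpha_L)$ of labels for these variables. An assignment $\sigma$ of labels *agrees with $\alpha$ at $i$* if $\sigma(u_i(c))=\alpha_i$.

> **Lemma 8.** For all $L\ge2$ and $\delta>0$ there are constants $\Delta,R$ and a finite label set with the following property. For constraint systems in which each variable occurs in exactly $\Delta$ constraints and each constraint has at most $R$ options, it is NP-hard to distinguish these cases:
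>
> **(a)** Some assignment agrees at all positions with an option of every constraint.
>
> **(b)** For every assignment, at most an $L^2\delta$ fraction of the constraints have an option with which it agrees at two or more positions.

*Proof.* Take an instance from Proposition 5. Create a constraint $c$ for each family $(e_{ii'})$ of edges indexed by the ordered pairs of distinct $i,i'\in[L]$. The variable $u_i(c)\in V_i$ is the tuple of the left ends of the edges $e_{ii'}$ and the right ends of the edges $e_{i'i}$, for $i'\ne i$. An option chooses a pair from $\Pi_e$ for every edge $e$ of the family, and $\alpha_i$ lists the resulting labels of the vertices in $u_i(c)$. Every variable occurs in $\Delta=(d_1d_2)^{L-1}$ constraints. A labeling that satisfies all edges gives (a).

Otherwise, fix an assignment $\sigma$, a pair $i\neq i'$, and all edges of the family except $e=e_{ii'}$. Then $u_i(c)$ depends only on the left end of $e$, and $u_{i'}(c)$ only on its right end. Hence $\sigma$ induces a labeling of the Label Cover instance. If $\sigma$ agrees with an option at $i$ and $i'$, this labeling satisfies $e$, which happens for at most a $\delta$ fraction of the edges. Summing over the pairs $i,i'$ gives (b). ∎

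### 3.2 The Construction

Fix $L$ and set
$$d=4L^2,\qquad \theta=\frac1{6Ld},\qquad \delta=\frac{\theta^2}{L^3}.$$
Take a constraint system from Lemma 8, and let
$$B=L(\lceil\log_2R\rceil+1),\qquad K=LB,\qquad g=L^3K+2.$$
Let $Z$ be a large multiple of $d$, to be fixed in Lemma 10. Put $Y=\Delta Z/d$ and $W=B\Delta Z$.

The layers are the pairs $(i,\beta)\in[L]\times[B]$, in any fixed order. For each variable $u\in V_i$, label $a$ and $\beta\in[B]$, create a *pool* $(u,a,\beta)$ of $Y$ lanes in layer $(i,\beta)$.

For each constraint $c$, create $Z$ depots indexed modulo $Z$, and $Z$ demands. The $z$-th demand leads from the $z$-th depot to the next one. Each of these demands has one route for every option $\alpha$ of $c$. In layer $(i,\beta)$, this route takes a lane from the pool $(u_i(c),\alpha_i,\beta)$. It remains to make one *choice* for each route and layer, namely the lane and its direction.

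The *demands at* a variable $u$ are the $\Delta Z$ demands whose constraints contain $u$. A *selection at $u$* gives each of them an option. The corresponding routes make $W$ *visits* to the pools of $u$, with $B$ visits per demand. Counting all visits of a routing shows that there are $KN/W$ variables. Under a selection, a label is *heavy* if more than $\theta\Delta Z$ of the selected options give it to $u$. Visits to pools of heavy labels are *heavy*, and the others are *light*.

Let $H$ be the bipartite multigraph with the demands on one side and the lanes and depots on the other. A demand is joined to its two depots. For each of its routes and each layer, it is also joined to the chosen lane. The depots and demands of one constraint form a cycle of length $2Z$ in $H$, which we call a *depot cycle*.

> **Definition 9.** A variable $u$ is *good* if the following hold.
>
> **(G1)** Under every selection at $u$, the number of light visits exceeds the number of distinct lanes they use by at most $W/L$.
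>
> **(G2)** Suppose a selection at $u$ gives the same option to all demands of the same constraint, and all selected options give $u$ the same label. Then the total imbalance on the lanes of $u$ is at most $W/L$.
>
> A demand is *clean* if the nodes within distance $g$ of it induce a tree in $H$. Parallel edges count as a cycle.

> **Lemma 10.** For a suitable constant $Z$, the choices can be made in deterministic polynomial time so that at most a $1/L$ fraction of the variables are not good and at most a $1/L$ fraction of the demands are not clean.

*Proof.* First make all choices independently and uniformly at random. We show that each failure probability tends to 0 as $Z\to\infty$, at a rate that depends only on $L$.

*Property (G1).* Fix a selection at $u$ and reveal the lanes of its light visits one by one. A pool of a label that is not heavy receives at most $\theta\Delta Z$ visits. Each light visit therefore repeats an earlier lane with conditional probability at most $\theta\Delta Z/Y=1/(6L)$. The probability of at least $W/L$ repetitions is at most
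$$\binom{W}{W/L}(6L)^{-W/L}\le(e/6)^{W/L}\le2^{-W/L}.$$
There are at most $R^{\Delta Z}$ selections, and $W/L\ge(\log_2R+1)\Delta Z$. So (G1) fails with probability at most $2^{-\Delta Z}$.

*Property (G2).* Fix one of the at most $R^\Delta$ selections in question. Its visits go to $B$ pools, each of which receives $\Delta Z$ visits. For a lane in these pools, $f-b$ has mean 0 and variance $\Delta Z/Y=d$. Hence $\mathbb E|f-b|\le\sqrt d=2L$, and the expected total imbalance is at most $2L\cdot BY=W/(2L)$. Changing one of the $W$ choices changes this total by at most 2. By McDiarmid's inequality, (G2) fails with probability at most $R^\Delta\exp(-W/(8L^2))$.

*Cleanliness.* In this paragraph, hidden constants depend on $L$ but not on $Z$, and $Z>g$. Suppose demand $j$ is not clean. Two paths of a breadth-first search tree and one further edge then form a connected subgraph of $H$ that contains $j$, has at most $2g+1$ edges, and has exactly one cycle. Let this subgraph contain $r$ lanes. Deleting them leaves $p$ pieces, each a subpath of a depot cycle. Since there is exactly one cycle, exactly $p+r$ of its edges are incident with lanes.

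We count the possible subgraphs of this kind. There are $O(1)$ shapes and $O(1)$ possibilities for the piece containing $j$. Given a neighboring lane or piece, each further piece or lane has $O(Z)$ possibilities, because a pool has $Y$ lanes and a variable has $\Delta Z$ demands. Each edge at a lane is specified by one of $O(1)$ route–layer pairs of its demand. This gives $O(Z^{p+r-1})$ possibilities. Each requires $p+r$ distinct choices to hit prescribed lanes, which has probability at most $Y^{-(p+r)}$. So $j$ is not clean with probability $O(1/Z)$.

*Derandomization.* Let $X$ be the fraction of variables that are not good plus the fraction of demands that are not clean. Fix $Z$ so that $\mathbb E X\le1/L$. Whether a variable is good depends only on the choices of the demands at it. Whether a demand is clean depends only on the choices of demands whose constraints are within distance $g$ of its own, where constraints are adjacent if they share a variable. Both sets of choices have constant size. Conditional expectations of $X$ can thus be computed exactly in polynomial time. We fix the choices one at a time, never increasing the conditional expectation, and obtain $X\le1/L$. ∎

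From now on the choices are fixed as in Lemma 10. The graph $G$ has polynomial size and maximum degree at most $\Delta ZR+1$.

### 3.3 Short Paths Follow Routes

> **Lemma 11.** Let $j$ be a clean demand and let $P$ be an $s_j$–$t_j$ path in $G$ of length $|P|\le L^3K$. Then $P$ contains all but at most $|P|/(KL)$ lanes of some route of $j$.

*Proof.* Project $G$ to $H$ by mapping each port to its demand, each lane vertex to its lane, and each depot to itself. Every edge maps to an edge or to a single node. The projection of $P$, together with all neighbors of its nodes, therefore lies in the tree induced by the nodes within distance $g$ of $j$. Root this tree at $j$.

For a demand $j'$, let $\Theta_{j'}$ be the union of its routes. If $j'=j$ or $j'$ lies on the projection of $P$, then $j'$ has no parallel edges, so its routes are internally disjoint.

A *detour* is a nontrivial subpath of $P$ whose ends lie in $\Theta_j$ and whose edges and inner vertices do not. Its ends are depots or ends of lanes, and it contains a port of another demand. Its projection avoids the root, so both ends project to the same child of $j$. The ends are distinct vertices, and hence are the two ends of a lane. Since $P$ is a path, it contains no inner vertex of that lane. Replacing every detour by its lane gives an $s_j$–$t_j$ path in $\Theta_j$, which is a route. It remains to show that every detour has length at least $KL$.

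Let $j'$ be a deepest demand on the projection of a detour. Starting at a port of $j'$, follow the detour in both directions until it first meets the parent of $j'$. This happens in both directions, because the ends of the detour project to a child of the root. The resulting subpath stays in $\Theta_{j'}$, since leaving through a child of $j'$ would lead to a deeper demand. Its ends are distinct, so the parent is a lane, and the subpath joins the ends of this lane without using it. In $\Theta_{j'}$, such a path contains a whole other route. Its length is therefore at least $KL$. ∎

*Proof of Theorem 7.* Suppose case (a) of Lemma 8 holds. Give each demand the option that agrees everywhere with the assignment. This routing uses only $B$ pools per variable, and so at most $(KN/W)\cdot BY=KN/d\le KN/L^2$ lanes. By (G2), the good variables contribute at most $KN/L$ to the imbalance. The other variables receive at most $KN/L$ visits in total. This proves (Yes).

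Now suppose case (b) holds. We first claim that **every routing uses at least $(1-4/L)KN$ distinct lanes**.

A routing determines a selection at each variable, with at most $1/\theta$ heavy labels. Call a constraint *exceptional* if one of its options gives heavy labels to two of its variables. Independently for each variable, pick a uniformly random heavy label, or an arbitrary label if none is heavy. For an exceptional constraint, this assignment agrees with an option at two positions with probability at least $\theta^2$. By (b), the fraction of exceptional constraints is at most $L^2\delta/\theta^2=1/L$.

The demands of exceptional constraints make at most $KN/L$ visits. Every other demand makes at most $B=K/L$ heavy visits. The variables that are not good receive at most $KN/L$ visits. Hence there are at least $(1-3/L)KN$ light visits at good variables. By (G1), at most $KN/L$ of them repeat a lane. This proves the claim.

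Let the paths $P_j$ have total length at most $L^2KN$. At most $N/L$ of them are longer than $L^3K$, and at most $N/L$ demands are not clean. Pick arbitrary routes for these demands, and pick the routes given by Lemma 11 for all others. The number of lanes used by this routing but contained in no $P_j$ is at most
$$\frac{2N}{L}\cdot K+\frac{L^2KN}{KL}\le\frac{3KN}{L},$$
where we used $K\ge L^2$. Together with the claim, this proves (No). ∎

We will apply Theorem 7 to the walks of robots, sometimes in a slightly modified graph. A walk *traverses* a lane if it goes from one end of the lane to the other without visiting a port in between.

> **Corollary 12.** Let $G$ come from a No-instance. Obtain $G'$ by replacing every edge with a path of length $M\ge1$ and then attaching any pendant trees. For each $j$, take a walk in $G'$ that visits $s_j$ and later $t_j$. If these walks have total length at most $L^2KNM$, then they traverse at least $(1-7/L)KN$ distinct lanes.

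*Proof.* List the depots, ports and lane ends that the $j$-th walk visits between $s_j$ and $t_j$, omitting immediate repetitions. Consecutive entries are joined in $G$ by an edge at a port or by a whole lane, which the walk has traversed. This gives a walk in $G$ that is shorter by a factor of at least $M$. Extract an $s_j$–$t_j$ path from it and apply (No). ∎

## 4 The Thresholds for Token Swapping and for Exchanges

In this section and the next, $O(\cdot)$ hides only absolute constants, independent of $L$.

We start with the upper bounds, which we also need for the reduction. The bound on swaps and the algorithm behind it are due to Miltzow et al. [17]. We include the short proof in order to count moves as well.

> **Lemma 13.** Suppose all robots have destinations, and let $D$ be the sum of their distances to them. A schedule with exchanges of energy at most $3D$ can be computed in polynomial time. If all vertices are occupied, the robots can also be brought to their destinations with at most $2D$ swaps.

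*Proof.* Say that a robot is *home* if it is at its destination. Let every other robot point to a neighboring vertex that is closer to its destination. Following the pointers, we find one of three situations.

- The pointers form a cycle of $r\ge2$ robots. Move them all simultaneously.
- A robot points to an empty vertex. Move it there.
- A robot points to a robot that is home. Exchange the two, and call this a *shove* of the second robot.

Repeat until all robots are home. Once a robot has been shoved, it stays within distance 1 of its destination. It never shoves anyone afterwards, since no other robot is home at that destination. So a robot that shoves has only ever moved toward its destination, and the number $x$ of shoves is at most $D$.

Every move decreases the total distance, except for the $x$ moves of shoved robots. The energy is therefore $D+2x\le3D$. If no vertex is empty, then $D$ of these moves occur on cycles, and a cycle of $r$ robots can be rotated with $r-1$ swaps. This gives at most $D+x\le2D$ swaps. ∎

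One swap decreases $D$ by at most 2, so Lemma 13 gives a 4-approximation for Token Swapping.

For the lower bounds, take a lane system from Theorem 7. Place a traveler on each $s_j$ with destination $t_j$, and a resident on every vertex that is not a depot. Each depot is the source of one demand and the target of one, so this is a valid instance.

The next lemma shows that two opposite streams of travelers can cross a lane so that almost every swap advances two of them. The ports that precede and follow a lane on a route are its *entry* and *exit* ports.

> **Lemma 14.** Suppose $f$ travelers stand on entry ports at the left end of a lane and $b$ stand on entry ports at its right end. Suppose their exit ports and the lane hold residents. Let $E=L^2+L|f-b|+f+b$. With $L\min(f,b)+O(E)$ swaps, we can move the travelers to their exit ports and the residents of these ports to the entry ports. These residents are displaced by $O(E)$ in total, and all other tokens keep their positions.

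*Proof.* Let the lane be $v_0,\dots,v_L$ and let $m=\min(f,b)$. We first specify the final positions of the residents. At each end, $m$ residents go from exit ports to entry ports at the same end, a distance of at most 2. The other $|f-b|$ residents go to the remaining entry ports, a distance of at most $L+2$.

Recall that $L$ is odd. Perform the following round $m$ times.

1. At each end of the lane, swap the token on that end with a traveler that has not yet moved and stands on an adjacent entry port.
2. Swap along $v_0v_1,v_2v_3,\dots,v_{L-1}v_L$.
3. Swap along $v_1v_2,v_3v_4,\dots,v_{L-2}v_{L-1}$.

This takes $m(L+2)$ swaps. A traveler inserted at $v_0$ is at $v_2,v_4,\dots,v_{L-1},v_L$ after successive rounds. In the next round it is placed on a port adjacent to $v_L$, within distance 2 of its exit port. The other direction is symmetric.

After the last round, consider the distances of the tokens from their specified final positions. The $L+1$ tokens now on the lane, the $L+1$ tokens originally on it, the $|f-b|$ unmoved travelers and the $|f-b|$ residents that must change sides are each at distance at most $L+2$. All other tokens on the ports involved are at distance at most 2. The total is $O(E)$, and Lemma 13 finishes with $O(E)$ swaps. ∎

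> **Lemma 15.** In a Yes-instance, $\frac12LKN+O(KN)$ swaps suffice.

*Proof.* Take the routing from (Yes), and swap every traveler onto the first port of its route. For $r=1,\dots,K$, apply Lemma 14 to each used lane of layer $r$. Before stage $r$, every traveler is on port $p_{r-1}$ of its route and all other vertices hold residents, so the lemma applies.

Summing over all used lanes gives
$$\sum(f+b)=KN,\qquad\sum L|f-b|\le2KN,\qquad\sum L^2\le KN.$$
Since $\min(f,b)\le(f+b)/2$, the stages use at most $\frac12LKN+O(KN)$ swaps. Afterwards every traveler is adjacent to its destination, and the residents have total displacement $O(KN)$. Lemma 13 finishes with $O(KN)$ further swaps. ∎

> **Lemma 16.** In any solution of the Token Swapping instance, a lane traversed by a traveler receives at least $2L-2$ swaps.

*Proof.* Every edge of the lane is swapped at least once. Suppose three of its edges are swapped exactly once, and call them $e_1,e_2,e_3$ in the order in which the traveler crosses them. Let $A$ be the set of lane vertices between $e_1$ and $e_2$, and let $A'$ be the set between $e_2$ and $e_3$. These vertices have degree 2 in $G$.

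The swap on $e_2$ moves some token $y$ from $A'$ to $A$. No earlier swap uses $e_2$ or $e_3$, so $y$ started in $A'$ and is a resident. No later swap uses $e_1$ or $e_2$, so $y$ ends in $A$. Thus $y$ does not end at its destination, a contradiction. ∎

*Proof of Theorem 1.* Consider a solution of a No-instance. If it has at most $L^2KN/2$ swaps, then the travelers make at most $L^2KN$ moves. By Corollary 12 and Lemma 16, it then has at least $(2L-2)(1-7/L)KN$ swaps. In either case, it has at least $2LKN-O(KN)$ swaps. By Lemma 15, the ratio between the optima of No- and Yes-instances is at least
$$\frac{2L-O(1)}{L/2+O(1)},$$
which exceeds $4-\varepsilon$ for large $L$. ∎

*Proof of Theorem 2.* For the algorithm, compute a minimum-distance matching of the free robots to vertices that are not destinations of marked robots. Use the matched vertices as their destinations. Every schedule defines such a matching, so the resulting sum of distances $D$ is at most OPT. Now apply Lemma 13.

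For hardness, use the same instance as above. A swap is an exchange of energy 2, so a Yes-instance has energy at most $LKN+O(KN)$. In a No-instance, travelers spend at least $L$ moves on each traversed lane. Each of the $L+1$ residents of that lane must also leave its vertex and return. By Corollary 12, the energy is at least
$$\min\{L^2,\;3L(1-7/L)\}\cdot KN=3LKN-O(KN).$$
The ratio tends to 3 as $L$ grows. ∎

## 5 Motion Planning without Exchanges

We now return to the model of [7], in which both collision rules apply.

*Proof of Theorem 3.* For the algorithm, route the marked robots one at a time along shortest paths, while all other robots rest on terminals. The destination of the moving robot is empty, since the instance is separated.

Suppose the next vertex $v$ of the path is occupied. A shortest path contains only two neighbors of $v$, so $v$ has a neighbor off the path. No neighbor of $v$ is a terminal, so this neighbor and the vertex after $v$ on the path are both empty. The robot on $v$ steps aside, the moving robot advances two steps, and the robot from $v$ returns. A path of length $\ell$ between terminals has at most $\ell/2$ terminals in its interior. Routing along it therefore costs at most $2\ell$, and the total energy is at most $2\cdot\mathrm{OPT}$.

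For hardness, take a lane system from Theorem 7. On each lane $v_0,\dots,v_L$, put residents on $v_1,v_3,\dots,v_{L-2}$ and attach a leaf to each of these vertices. For each demand $j$, attach new vertices $s'_j$ to $s_j$ and $t'_j$ to $t_j$, and give each new vertex two leaves. Add a traveler from $s'_j$ to $t'_j$. All other vertices are empty. This instance is separated.

In a Yes-instance, the residents of the used lanes step onto their leaves, the travelers follow their routes one at a time, and the residents return. The energy is at most
$$N\big(K(L+2)+4\big)+(L-1)\frac{KN}{L^2}=LKN+O(KN).$$
In a No-instance, each traversed lane costs at least $L$ moves of travelers and $L-1$ moves of its residents. By Corollary 12, the energy is at least $2LKN-O(KN)$. The ratio tends to 2 as $L$ grows. ∎

To defeat an additive error, we keep the number of robots fixed and stretch the graph.

*Proof of Theorem 4.* Let $\rho=16C$, and take a lane system from Theorem 7 with $L=2\rho+1$. Let $k$ be $N$ plus $\rho$ times the number of lanes, and let $M=k^C$. Replace every edge by a path of length $M$.

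On each lane, put $\rho$ residents within distance $\rho$ of the midpoint, and attach $\rho$ empty leaves to the left end. For each demand $j$, add a traveler from a new leaf at $s_j$ to a new leaf at $t_j$. This instance has $k$ robots and polynomial size.

Any routing yields a schedule: park the residents of the used lanes on their leaves, send the travelers one at a time, and bring the residents back. So the instance is feasible. In a Yes-instance, this schedule has energy at most
$$N\big((K(L+2)+2)M+2\big)+2\rho LM\cdot\frac{KN}{L^2}\le2LKNM.$$
The hypothetical algorithm would then return a schedule of energy at most $2C\cdot LKNM+M\le3C\cdot LKNM$.

Now consider a schedule for a No-instance. Robots cannot pass each other in the interior of a lane. Hence every resident of a traversed lane must reach an end of that lane and return, which takes at least $2(LM/2-\rho)\ge LM/2$ moves. By Corollary 12, either the energy exceeds $L^2KNM$, or at least $KN/2$ lanes are traversed. In both cases the energy is at least $\rho LKNM/4=4C\cdot LKNM$. The algorithm would therefore distinguish the two cases of Theorem 7. ∎

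## 6 Conclusion

We determined the polynomial-time approximation thresholds of three problems of minimizing total movement: 4 for Token Swapping, 3 for GCMP with exchanges, and 2 for GCMP on separated instances. In each case, no efficient algorithm can exploit the sharing of paths well enough to improve on a simple local rule in the worst case. For unrestricted GCMP we proved only the lower bound of Theorem 4, and we do not determine its threshold.

Three questions remain.

1. Do the three thresholds drop on planar graphs or on subgrids? Our construction relies on expansion and is far from planar.
2. Is 2 the threshold for Token Swapping on trees? Paths in a tree are unique, so a different source of hardness would be needed.
3. Can one compute in polynomial time a schedule for GCMP of energy $(\log k)^{O(1)}\cdot\mathrm{OPT}+k^{O(1)}$? By Theorem 4, the first factor cannot be replaced by a constant.
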